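\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{asp}{Assumption}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{exam}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Ergodicity and Phase Transition of Switching Diffusions with Past-Dependent Switching Having Unbounded Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This work finds the order at which the memory of a switching mechanism must fade for a recurrent switching diffusion to be ergodic. Suppose that the part of the path older than $t$ changes the logarithms of the switching rates by at most $c/\sqrt t$. For $c$ below an explicit bound, there is a unique invariant probability measure, and the process converges to it in total variation on every finite window. Countably many regimes are allowed. For large $c$, uniqueness fails, even for an Ornstein--Uhlenbeck process with four regimes and almost constant rates.

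The proofs also settle the critical order in the uniqueness problem for $g$-measures. We construct a strictly positive $g$-function on two letters, with variations at most $50/\sqrt n$, that has two $g$-measures. Uniqueness and mixing hold whenever the constant is less than $2\sqrt2$.
\end{abstract}

\section{Introduction}\label{sec:int}
In models of populations, communication traffic and markets, a continuously varying quantity is often driven by an environment that changes abruptly. A switching diffusion describes such a system by a pair $(X(t),\alpha(t))$. The regime $\alpha(t)$ moves in a discrete set and selects the drift and diffusion coefficients of $X(t)$. Changes of regime may respond to what has happened before, and there is often no natural bound on how far back this influence reaches.

The theory for a regime process that is an autonomous Markov chain is presented in \cite{MY}. Rates that depend on the current position are treated in \cite{YZ}. Nguyen and Yin \cite{NY16,NY18} allowed countably many regimes and rates that depend on the path over an interval $[t-r,t]$. They proved in \cite{NY18} that irreducibility and a Lyapunov condition imply ergodicity, for every finite $r$. Equations with infinite delay and Markovian switching are studied in \cite{ZX}, where ergodicity under past-dependent switching is singled out as a question on which little is known.

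This paper asks how much memory the implication from recurrence to ergodicity can tolerate. The question is difficult even without the diffusion. In discrete time it is the uniqueness problem for chains with complete connections, or $g$-measures \cite{Ke}. Let $v_n$ be the largest change in the logarithm of a transition probability that can be caused by the past beyond the last $n$ symbols. For strictly positive kernels on a finite alphabet, the following is known.

Doeblin and Fortet \cite{DF} proved uniqueness when $\sum v_n<\infty$, and Harris \cite{Ha} and Berbee \cite{Be} weakened this condition. Bramson and Kalikow \cite{BK} showed that $v_n\to0$ is not enough. Johansson and \"Oberg \cite{JO} proved that $\sum v_n^2<\infty$ suffices. Berger, Hoffman and Sidoravicius \cite{BHS} gave, for each $p>2$, a counterexample with $\sum v_n^p<\infty$. Uniqueness was extended to $v_n=o(n^{-1/2})$ by Johansson, \"Oberg and Pollicott \cite{JOP}. Berger, Conache, Johansson and \"Oberg \cite{BCJO} extended it to $\limsup\sqrt n\,v_n<2$ and suggested that a phase transition might occur at this order. To our knowledge, no example of nonuniqueness with $v_n=O(n^{-1/2})$ has been given.

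Our main result is that this phase transition occurs, both for $g$-measures and for switching diffusions. Theorems \ref{thm:g} and \ref{thm:ou} give examples of nonuniqueness at the critical order. Theorem \ref{thm:erg} proves ergodicity of switching diffusions with unbounded memory up to an explicit constant. Its discrete counterpart, Theorem \ref{thm:ergg}, gives uniqueness and convergence from every past as soon as
$$\liminf_{n\to\infty}\frac1{\log n}\sum_{k\le n}v_k^2<8.$$
Hence there is a finite critical constant for $g$-measures, and it lies in $[2\sqrt2,50]$. We do not determine its value.

The ergodic theorem builds on the block couplings and Hellinger estimates of \cite{JOP,BCJO}. We add a sharper estimate of the overlap of two path laws, and a zero--one argument that turns positive overlap into convergence. The counterexamples share with \cite{BK,BHS} the idea that long time scales pass a sign to shorter ones through weak biases. At the critical order, however, each such transmission fails with a probability bounded away from zero, so the errors cannot be summed over the scales. The new ingredient is a relay in which each scale carries an unbounded real number and transmits only a bounded correction to it. Transmitting the receiver's error in place of the message is an idea from feedback coding \cite{SK}.

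Section \ref{sec:for} sets up the model and the two measures of memory that we use. Ergodicity is proved in Section \ref{sec:erg}, and the phase transition in Section \ref{sec:pt}. Two technical lemmas are proved in an appendix.

\section{Formulation}\label{sec:for}
Let $S$ be a finite or countable set and $E=\R^d\times S$. Denote by $\HH$ the set of histories $\phi:(-\infty,0]\to E$ whose first component is continuous and whose second component is a right-continuous step function. With the $\sigma$-algebra generated by the evaluations, $\HH$ is a standard Borel space. We write $\phi\sim_t\psi$ if $\phi=\psi$ on $[-t,0]$. For $Z=(X,\alpha)$, let $Z_t=\{Z(t+u):u\le0\}$ be the segment process. Let $Z_{t-}$ be the same segment with terminal regime $\alpha(t-)$.

Given measurable rates $q_{ij}:\HH\to[0,\infty)$, $i\ne j$, put $q_i=\sum_{j\ne i}q_{ij}$. We consider
\begin{equation}\label{eq:model}
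\begin{cases}
dX(t)=b(X(t),\alpha(t))\,dt+\sigma(X(t),\alpha(t))\,dW(t),\\
\alpha\text{ jumps from $i$ to $j$ with intensity }q_{ij}(Z_{t-}),
\end{cases}
\end{equation}
where $W$ is a standard Brownian motion. Let $\LL_i$ be the generator of the diffusion in regime $i$.

\begin{asp}\label{asp}
\begin{itemize}
\item[(i)] For each $i$, $b(\cdot,i)$ and $\sigma(\cdot,i)$ are locally Lipschitz. Also $M:=\sup_{i,\phi}q_i(\phi)<\infty$.
\item[(ii)] There are $C_1,C_2>0$ and $V:E\to[1,\infty)$, of class $C^2$ in $x$ and with compact sublevel sets, such that, whenever $\phi(0)=(x,i)$,
$$\LL_iV(x,i)+\sum_{j\ne i}q_{ij}(\phi)[V(x,j)-V(x,i)]\le-C_1V(x,i)+C_2.$$
\item[(iii)] There is $i^*\in S$ such that $\sigma\sigma^\top(x,i^*)$ is positive definite for all $x$. Every $i$ leads to $i^*$ through finitely many transitions $j\to l$ with $\underline q_{jl}:=\inf_\phi q_{jl}(\phi)>0$.
\end{itemize}
\end{asp}

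By (i) and (ii), $\LL_iV\le MV+C_2$, so the diffusion in a fixed regime does not explode. The solution of \eqref{eq:model} with $Z_0=\phi$ is therefore constructed one jump at a time, as in \cite{NY16}. We denote its law by $\PP_\phi$, and the transition semigroup of $Z_t$ by $P_t$.

The construction can be expressed by a density. Define a $\sigma$-finite measure $\mathfrak m$ on paths over $[0,T]$ that start at $\phi(0)$ as follows. Choose the successive regimes according to counting measure and the ordered jump times according to Lebesgue measure. Then solve the equation for $X$ along this regime path. With respect to $\mathfrak m$, the law $\PP_\phi$ has density
\begin{equation}\label{eq:dens}
p_\phi=\prod_{0<t\le T:\ \alpha(t)\ne\alpha(t-)}q_{\alpha(t-)\alpha(t)}(Z_{t-})\;
\exp\Big(-\int_0^Tq_{\alpha(t)}(Z_t)\,dt\Big).
\end{equation}

Let $\CP_R$ be the set of probability measures $\mu$ on $\HH$ with $\int V(\phi(0))\,\mu(d\phi)\le R$, and put $R_0=2C_2/C_1$. It\^o's formula and localization give
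$$\E_\phi V(Z(t))\le e^{-C_1t}V(\phi(0))+(1-e^{-C_1t})C_2/C_1.$$
Thus $P_t$ preserves $\CP_{R_0}$, and for $R\ge R_0$,
\begin{equation}\label{eq:ret}
\mu\in\CP_R,\quad t\ge C_1^{-1}\log(2R/R_0)\quad\Longrightarrow\quad\mu P_t\in\CP_{R_0}.
\end{equation}

We measure the memory of the rates by
\begin{align*}
h(t)&=\sup_{i}\sup_{\phi\sim_t\psi}\sum_{j\ne i}\Big(\sqrt{q_{ij}(\phi)}-\sqrt{q_{ij}(\psi)}\Big)^2,\\
v(t)&=\sup_{i\ne j}\sup_{\phi\sim_t\psi}\Big|\log\frac{q_{ij}(\phi)}{q_{ij}(\psi)}\Big|,
\end{align*}
with $0/0=1$. Both functions are nonincreasing, and $h\le\min\{2M,Mv^2/2\}$. Set
$$\kappa=\liminf_{t\to\infty}\frac1{\log t}\int_0^th(u)\,du.$$
If $\kappa<\infty$, then $h(t)\to0$. If $v(t)\le c/\sqrt t$ for large $t$, then $\kappa\le Mc^2/2$.

The segment $Z_t$ contains the initial history, so it cannot converge in total variation. We use instead
$$\|\mu-\nu\|_m=\sup\{|\mu(B)-\nu(B)|:\ B\text{ is determined by }\phi|_{[-m,0]}\}.$$

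\begin{rmk}
Rates with finite memory, as in \cite{NY18}, have $\kappa=0$. Our rates need only be measurable and may depend on the past of both components. On the other hand, our Lyapunov function depends only on the present state, and (iii) is uniform in the past.
\end{rmk}

We also consider discrete time. Let $S$ be finite. A \emph{$g$-function} is a continuous, strictly positive probability kernel $g(a\,|\,x)$ from pasts $x=(x_{-1},x_{-2},\dots)$ to letters $a\in S$. A \emph{$g$-measure} is a stationary law on $S^\Z$ under which $g$ is the conditional law of $x_0$ given the past. We put
$$v_n=\sup\big\{|\log g(a\,|\,x)-\log g(a\,|\,y)|:\ a\in S,\ x_{-k}=y_{-k}\text{ for }1\le k\le n\big\}.$$

\section{Ergodicity}\label{sec:erg}
Assumption \ref{asp} is in force for the switching diffusions of this section. We use one of the following conditions on the memory.
\begin{itemize}
\item[(H1)] $\kappa<1$.
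\item[(H2)] $\kappa<2$ and $v(t)\to0$ as $t\to\infty$.
\end{itemize}
The proofs of the first two lemmas are deferred to the appendix.

\begin{lm}\label{lm:small}
There are $\eps_0\in(0,1]$ and a probability measure $\nu_0$ on $E$ such that $\PP_\phi\{Z(2)\in\cdot\}\ge\eps_0\nu_0$ whenever $V(\phi(0))\le4R_0$.
\end{lm}

\begin{lm}\label{lm:over}
Let $a\ge0$, $\phi\sim_a\psi$ and $I=\int_a^{a+T}h(u)\,du$. Let $\omega=\int\min\{p_\phi,p_\psi\}\,d\mathfrak m$ be the probability that maximally coupled solutions from $\phi$ and $\psi$ agree on $[0,T]$. Then
\begin{equation}\label{eq:o1}
\omega\ge\max\big\{\tfrac12e^{-I},\,1-\sqrt I\big\}.
\end{equation}
If $v(a)\le1$, then also
\begin{equation}\label{eq:o2}
\omega\ge\exp\Big(-\frac{1+v(a)}2\,I-\sqrt I\Big).
\end{equation}
\end{lm}

In the next lemma, it is essential that $\delta$ does not depend on $m$.

\begin{lm}\label{lm:delta}
Suppose that {\rm(H1)} or {\rm(H2)} holds. There is $\delta>0$ such that, for all $m>0$ and $R\ge R_0$, one can find $T$ with
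$$\|\mu P_T-\nu P_T\|_m\le1-\delta\quad\text{for all }\mu,\nu\in\CP_R.$$
\end{lm}

\begin{proof}
By \eqref{eq:ret}, it suffices to treat $R=R_0$.

\emph{Step 1: constants.} There are $\beta>0$ and $c\in(0,\frac12]$ such that $\beta\kappa<1$ and
\begin{equation}\label{eq:o3}
\omega\ge ce^{-\beta I}
\end{equation}
in Lemma \ref{lm:over}, for all large $a$ and all $T$. Under (H1), take $\beta=1$ and $c=\frac12$. Under (H2), take $\beta=\frac12+\eps$ with $\eps$ small, and use \eqref{eq:o2} with $v(a)\le\eps$ and $\sqrt I\le\eps I/2+1/(2\eps)$.

Fix $\kappa'>\kappa$ with $\beta\kappa'<1$. Choose an integer $\Lambda\ge2$ such that \eqref{eq:o3} holds for $a\ge\Lambda$ and $c\Lambda^{1-\beta\kappa'}\ge1$. Put
$$\rho_1=\tfrac14\eps_0e^{-2M\Lambda},\qquad
\rho_k=c\exp\Big(-\beta\int_{\Lambda^{k-1}}^{\Lambda^k}h\Big)\quad(k\ge2),\qquad
\pi_k=\rho_1\cdots\rho_k.$$
For infinitely many $k$ we have $\int_0^{\Lambda^k}h\le\kappa'(k+1)\log\Lambda$. Along these $k$, the numbers $\Lambda^k\pi_k$ are bounded away from zero. Hence
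\begin{equation}\label{eq:div}
\sum_k\Lambda^k\pi_k=\infty.
\end{equation}
Since $h$ is bounded, there is an integer $B$ with
\begin{equation}\label{eq:B}
B\Lambda^k\ge2+\Lambda^k+C_1^{-1}\log(2/\pi_k)\quad\text{for all }k\ge1.
\end{equation}

\emph{Step 2: one cycle of the coupling.} Start from a pair of random histories whose marginal laws belong to $\CP_{R_0}$. We proceed in stages, with stage $k$ ending at time $2+\Lambda^k$. Given everything that precedes a stage, each copy evolves during that stage by its own transition law. Thus each copy solves \eqref{eq:model}.

With probability at least $\frac12$, both initial states satisfy $V\le4R_0$. Couple the states at time $2$ by Lemma \ref{lm:small}, and then apply \eqref{eq:o1} with $a=0$. The paths agree on $[2,2+\Lambda]$ with probability at least $\rho_1$. Using auxiliary randomness, select a subevent of probability exactly $\rho_1$ and call it success in stage $1$.

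After $k-1$ successes, the histories agree over the last $\Lambda^{k-1}$ units of time. In stage $k$ we couple the paths maximally. By \eqref{eq:o3}, we can declare success, which implies agreement throughout the stage, with conditional probability exactly $\rho_k$.

Let $J$ be the first unsuccessful stage. After that stage, let the copies run independently. Since $\rho_k\le\frac12$, we have $J<\infty$ almost surely and $\PP\{J=k\}\ge\pi_k$. Conditionally on $J=k$, both marginal laws at time $2+\Lambda^k$ therefore belong to $\CP_{R_0/\pi_k}$. End the cycle at time $B\Lambda^J$. By \eqref{eq:ret} and \eqref{eq:B}, the marginal laws at that time, conditionally on $J$, belong to $\CP_{R_0}$.

\emph{Step 3: renewal.} Repeat the construction, each time conditionally on the outcomes $J$ of the earlier cycles. These outcomes are then independent and identically distributed, and their law does not depend on $\mu$ or $\nu$. By \eqref{eq:div}, the mean length of a cycle is infinite. If $\mathcal N(U)$ is the number of cycles begun by time $U$, the elementary renewal theorem gives $\E\mathcal N(U)/U\to0$.

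Call a time $u$ \emph{good} if it lies in a cycle with $J\ge2$ and the time elapsed in that cycle belongs to $[2+m,2+\Lambda^{J-1}]$. At a good time, the copies agree on $[u-m,u]$. In an initial piece of length $y$ of any cycle, the good times have measure at least
$$\min\{y,\Lambda^{J-1}\}-m-2\ge\frac y{B\Lambda}-m-2.$$
Consequently,
$$\frac1U\int_0^U\PP\{u\text{ is good}\}\,du\ge\frac1{B\Lambda}-(m+2)\frac{\E\mathcal N(U)}U.$$
So some deterministic time $T$ is good with probability at least $\delta=1/(2B\Lambda)$. This event depends only on the outcomes of the cycles, so the same $T$ works for all $\mu$ and $\nu$.
\end{proof}

\begin{thm}\label{thm:erg}
Suppose that Assumption {\rm\ref{asp}} and one of {\rm(H1)}, {\rm(H2)} hold. Then $Z_t$ has a unique invariant probability measure $\mu^*$. For every $\phi\in\HH$ and $m>0$,
$$\lim_{t\to\infty}\|P_t(\phi,\cdot)-\mu^*\|_m=0,$$
uniformly over histories for which $V(\phi(0))$ is bounded by a given constant.
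\end{thm}

\begin{proof}
Define
$$\Delta_m(t)=\sup_{\mu,\nu\in\CP_{R_0}}\|\mu P_t-\nu P_t\|_m.$$
Since $P_t$ preserves $\CP_{R_0}$, this decreases in $t$ to a limit $\Delta_m$. We claim that $\Delta:=\sup_m\Delta_m$ is zero.

Suppose that $\Delta>0$. Fix $m$, and take $T$ from Lemma \ref{lm:delta} with $R=R_0/\Delta$. Let $m'\ge m$, $t\ge0$ and $\mu,\nu\in\CP_{R_0}$. We can couple $\mu P_t$ and $\nu P_t$ so that the histories agree on $[-m',0]$ outside an event $F$. Enlarging $F$ by auxiliary randomness, we may assume that
$$\PP(F)=\max\{\Delta_{m'}(t),\Delta\}.$$
Conditionally on $F$, both marginal laws belong to $\CP_R$, and Lemma \ref{lm:delta} applies. Outside $F$, \eqref{eq:o1} lets us continue the agreement for time $T$, except with probability $\sqrt{Th(m')}$. Therefore
$$\Delta_m(t+T)\le(1-\delta)\max\{\Delta_{m'}(t),\Delta\}+\sqrt{Th(m')}.$$
Let $t\to\infty$ and then $m'\to\infty$. We obtain $\Delta_m\le(1-\delta)\Delta$ for every $m$, a contradiction.

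For $\mu\in\CP_{R_0}$ and $s\ge0$, we now have $\|\mu P_{t+s}-\mu P_t\|_m\le\Delta_m(t)\to0$. So the restrictions of $\mu P_t$ to each window converge in total variation, uniformly in $\mu$. The limits are consistent and independent of $\mu$. By Kolmogorov's extension theorem, they define a probability measure $\mu^*$ on $\HH$. For $m'\ge m$, \eqref{eq:o1} gives
$$\|\mu P_{t+s}-\mu^*P_s\|_m\le\|\mu P_t-\mu^*\|_{m'}+\sqrt{sh(m')}.$$
Letting $t\to\infty$ and then $m'\to\infty$ shows that $\mu^*P_s=\mu^*$. The asserted convergence follows from \eqref{eq:ret}. Integrating it against any invariant probability measure proves uniqueness.
\end{proof}

\begin{thm}\label{thm:ergg}
Let $g$ be a $g$-function with
$$\liminf_{n\to\infty}\frac1{\log n}\sum_{k\le n}v_k^2<8.$$
Then there is a unique $g$-measure. For each $m$, the law of $(x_t,\dots,x_{t+m})$ converges to the corresponding marginal as $t\to\infty$, uniformly in the initial past. In particular, the $g$-measure is mixing.
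\end{thm}

\begin{proof}
Put $v(t)=v_{\lfloor t\rfloor}$ and $h=v^2/4$. Then (H2) holds. Interpret $\sim_a$ as agreement of the last $a$ symbols. The appendix proves Lemma \ref{lm:over} in this setting as well, for integers $a$ and $T$. Any two pasts are related by $\sim_0$, so Lemma \ref{lm:small} is not needed, and each $\CP_R$ may be replaced by the set of all laws. The proofs of Lemma \ref{lm:delta} and Theorem \ref{thm:erg} now apply at integer times, with $v_0^2/4$ as the bound on $h$.
\end{proof}

\begin{exam}
Suppose that Assumption \ref{asp} holds with
$$q_{ij}(\phi)=\hat q_{ij}\exp\Big(\int_0^\infty w(u)f_{ij}(\phi(-u))\,du\Big),\qquad|f_{ij}|\le1,\quad w\in L^1.$$
Then $v(t)\le2\int_t^\infty|w|$. Theorem \ref{thm:erg} applies whenever $w(u)=o(u^{-3/2})$, whatever the size of $w$.
\end{exam}

\begin{exam}\label{ex:ren}
The constant in (H1) cannot be increased. This follows from a renewal mechanism of a classical type; compare \cite{Ho}. Let $S=\{1,2\}$, $dX=-X\,dt+dW$ and $q_{21}=1$. Let $q_{12}(\phi)=c/(1+\tau)$, where $\tau\in[0,\infty]$ is the time since the last visit to regime $2$. Assumption \ref{asp} holds with $i^*=1$, and $\kappa=c$. For $c>1$, the holding time in regime $1$ has finite mean. There is then one stationary solution that alternates between the regimes and another that stays in regime $1$.
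\end{exam}

\section{Phase Transition at the Critical Order}\label{sec:pt}
In Example \ref{ex:ren}, a transition becomes impossible after certain histories. We now show that uniqueness fails at the critical order even when all transitions are uniformly possible. The main results are the following.

\begin{thm}\label{thm:g}
For every $\eps>0$, there is a $g$-function on $\{-1,1\}$ with
$$\big|g-\tfrac12\big|\le\eps,\qquad v_n\le\frac{50}{\sqrt n}\quad(n\ge1),$$
that has two $g$-measures $\mu^\pm$ with $\int x_0\,d\mu^-<0<\int x_0\,d\mu^+$.
\end{thm}

\begin{thm}\label{thm:ou}
Let $X=(X^0,X^1)\in\R^2$, $\alpha=(\alpha^0,\alpha^1)\in\{-1,1\}^2$ and
\begin{equation}\label{eq:ou}
dX(t)=(\alpha(t)-X(t))\,dt+dW(t).
\end{equation}
For every $\eps\in(0,\frac14)$, there are rates $q_{ij}$ with the following properties.
\begin{itemize}
\item[\rm(i)] They depend only on the past of $X$ and are continuous for locally uniform convergence.
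\item[\rm(ii)] They satisfy Assumption {\rm\ref{asp}}, $|q_{ij}-\frac14|\le\eps$ for all $i\ne j$, and $v(t)\le150/\sqrt t$ for $t\ge1$.
\item[\rm(iii)] The system has two stationary solutions, for which the means of $\alpha^1$ have opposite signs.
\end{itemize}
\end{thm}

Theorems \ref{thm:ergg} and \ref{thm:g} have an immediate consequence.

\begin{cor}
Let $c_*$ be the infimum of $\limsup_n\sqrt n\,v_n$ over the $g$-functions that have more than one $g$-measure. Then $2\sqrt2\le c_*\le50$. In particular, let $w_n>0$ be a sequence such that $\sqrt n\,w_n$ has a limit in $[0,\infty]$. The condition $v_n=O(w_n)$ guarantees uniqueness if and only if this limit is zero.
\end{cor}

One construction proves both theorems. Time runs over $\Z$ for the chain and over $\R$ for the diffusion. Take $A=7/2$ for the chain and $A=10$ for the diffusion. For a large integer $N$, put
$$n_k=9^{k-1}N,\qquad a_k=\frac A{\sqrt{n_k}}\qquad(k\ge1).$$
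Then
\begin{equation}\label{eq:sums}
\sum_{j\ge k}a_j=\tfrac32a_k,\qquad\sum_{l\ge1}a_{k+2l}=\tfrac18a_k.
\end{equation}
Let $\chi(y)=\max\{-1,\min\{1,y\}\}$. Write $\av f_k(t)$ for the average of $f(u)$ over $u\in[t-n_k,t)$.

We define functionals $\theta_k$ and $s_k$ of the path by $\theta_0=0$ and
\begin{align}
\theta_k(t)&=\av{\theta_{k-1}}_k(t-n_k)+O_k(t),\label{eq:theta}\\
s_k(t)&=\chi\big(\theta_{k+1}(t-n_k)-\theta_{k-1}(t-n_k)\big).\label{eq:s}
\end{align}
The correction $s_k$ will be written into the path as a bias of size $a_k$. The functional $O_k$ reads its average back from the path. The two models differ only in how this is done.

\emph{The chain.} Put $\eta_k(t)=(x_{t-1})^{k-1}$, and define
\begin{gather}
O_k=\frac1{a_k}\Big\langle\eta_k\Big(x-\sum_{1\le j\le k-2}a_js_j\eta_j\Big)\Big\rangle_k,\label{eq:O1}\\
G=\sum_{k\ge1}a_ks_k\eta_k,\qquad g(\pm1\,|\,x_{t-1},x_{t-2},\dots)=\frac{1\pm G(t)}2.\notag
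\end{gather}

\emph{The diffusion.} Define the increments of $Y=(Y^0,Y^1)$ by $dY=dX+X\,dt$. They are continuous functionals of $X$. All congruences below are modulo $2$. For $e\in\{0,1\}$ and $k\equiv e$, define
\begin{gather}
O_k(t)=\frac{Y^e(t)-Y^e(t-n_k)}{a_kn_k}-\frac1{a_k}\sum_{1\le j\le k-2,\ j\equiv e}a_j\av{s_j}_k(t),\label{eq:O2}\\
G^e=\sum_{k\equiv e}a_ks_k,\qquad q_{ij}=\tfrac14\big(1+j^0G^0+j^1G^1\big),\quad j=(j^0,j^1)\ne i.\notag
\end{gather}
Here we write $G=(G^0,G^1)$ and $|G|=|G^0|+|G^1|$.

The definitions are not circular. Indeed, $O_k$ involves $s_j$ only for $j\le k-2$, and these involve only $\theta_0,\dots,\theta_{k-1}$. All the functionals commute with time shifts. Also $|G|\le\frac32a_1$, which tends to zero as $N\to\infty$.

\begin{lm}\label{lm:mem}
The functional $s_k(t)$ is a continuous function of the path on $[t-22n_k,t-n_k]$. For the chain, the right endpoint can be omitted. If two paths agree over the last $\tau\ge1$ units of time, their values of $G$ differ by at most $3A\sqrt{22/\tau}$.
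\end{lm}

\begin{proof}
Let $r_k=2(n_1+\dots+n_k)\le\frac94n_k$. We show by induction that $\theta_k(t)$ is a continuous function of the path on $[t-r_k,t]$, or on $[t-r_k,t)$ for the chain. The first term in \eqref{eq:theta} reaches back by at most $2n_k+r_{k-1}=r_k$. In $O_k$, the terms $s_j$ reach back by at most $n_k+n_{k-2}+r_{k-1}\le r_k$, and the others by at most $n_k+1$. This completes the induction. Hence $s_k$ reaches back by at most $n_k+r_{k+1}\le22n_k$.

Let $k$ be the least index with $22n_k>\tau$. The terms of $G$ with smaller index agree for the two paths. The rest differ by at most $2\sum_{j\ge k}a_j=3a_k\le3A\sqrt{22/\tau}$.
\end{proof}

For $K\ge1$, define the \emph{truncated models} $(K,\pm)$ by setting
$$\theta_{K+1}\equiv\pm\frac{K+1}2,\qquad s_k\equiv0\quad(k>K),$$
and keeping \eqref{eq:theta} and \eqref{eq:s} for $k\le K$. The functionals $\theta_1,\dots,\theta_K$ and $s_1,\dots,s_{K-1}$ are unchanged. The resulting bias $G^{K,\pm}$ therefore satisfies
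\begin{equation}\label{eq:unif}
\sup|G^{K,\pm}-G|\le3a_K.
\end{equation}

The truncated models have finite memory and uniformly positive transitions. For the diffusion, Assumption \ref{asp} holds with $V=1+|x|^2$, since $\LL_iV\le-V+5$. By Theorems \ref{thm:erg} and \ref{thm:ergg}, each truncated model has a stationary solution, which we define for all times. Let $\F_t=\sigma(x_u:u<t)$ for the chain and $\F_t=\sigma(Z(u):u\le t)$ for the diffusion.

\begin{lm}\label{lm:chan}
If $N$ is large enough, then in every truncated model, for $1\le k\le K$ and both choices of sign,
\begin{equation}\label{eq:chan}
\E\Big[\exp\Big(\pm5\big(O_k(t)-\av{s_k}_k(t)\big)\Big)\,\Big|\,\F_{t-n_k}\Big]\le e^{7/4}.
\end{equation}
\end{lm}

\begin{proof}
Write $G$ for the bias of the truncated model.

\emph{The chain.} Let $\xi_u=x_u-G(u)$. Given $\F_u$, this variable has mean zero and lies in an interval of length $2$. The expression averaged in \eqref{eq:O1} equals
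$$\eta_k(u)\xi_u+a_ks_k(u)+\sum_{l\ge1}a_{k+2l}s_{k+2l}(u)+x_{u-1}w(u),$$
where $w$ is the sum of $a_js_j$ over $j\ge\max\{1,k-1\}$ with $j\not\equiv k$. We have $|w|\le\frac{27}8a_k\le4a_k$. By Lemma \ref{lm:mem}, $w(u)$ is $\F_{u-1}$-measurable.

Substitute $x_{u-1}=\xi_{u-1}+G(u-1)$ in the last term, except at the first time $u=t-n_k$. Using \eqref{eq:sums}, we obtain
$$O_k(t)-\av{s_k}_k(t)=\frac1{a_kn_k}\sum_{u=t-n_k}^{t-1}c_u\xi_u+\zeta,\qquad|\zeta|\le\frac18+6a_1+\frac4N.$$
Here $c_u=\eta_k(u)+w(u+1)\mathbf 1_{\{u<t-1\}}$ is $\F_u$-measurable, and $|c_u|\le1+4a_1$. By Hoeffding's lemma, applied successively, the logarithm of the left side of \eqref{eq:chan} is at most
$$5\Big(\frac18+6a_1+\frac4N\Big)+\frac{25(1+4a_1)^2}{2A^2}.$$
As $N\to\infty$, this tends to $\frac58+\frac{50}{49}<\frac74$.

\emph{The diffusion.} Let $e\equiv k$. The form of the rates gives $\sum_{j\ne i}q_{ij}(j^e-i^e)=G^e-i^e$. Thus
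$$d\alpha^e=(G^e-\alpha^e)\,dt+d\Xi,$$
where $\Xi$ is a compensated sum of jumps of size $\pm2$, with total intensity at most $1$. By \eqref{eq:ou},
$$dY^e=G^e\,dt+d\Xi+dW^e-d\alpha^e.$$
Let $H$ be the increment of $\Xi+W^e$ over $[t-n_k,t]$. Then \eqref{eq:sums} and \eqref{eq:O2} give
$$O_k(t)-\av{s_k}_k(t)=\frac H{a_kn_k}+\zeta,\qquad|\zeta|\le\frac18+\frac2{A\sqrt N}.$$
For $|\lambda|\le\frac12$, the exponential martingale of $\lambda(\Xi+W^e)$ yields
$$\log\E[e^{\lambda H}\,|\,\F_{t-n_k}]\le n_k\Big(\frac{\lambda^2}2+e^{2|\lambda|}-1-2|\lambda|\Big)\le4n_k\lambda^2.$$
Take $\lambda=\pm5/(a_kn_k)$. The logarithm of the left side of \eqref{eq:chan} is then at most $\frac58+N^{-1/2}+1$, which is less than $\frac74$ for large $N$.
\end{proof}

The reading error in Lemma \ref{lm:chan} is of order one at every scale. The next lemma shows that the sign imposed at scale $K+1$ nevertheless reaches the first scale, uniformly in $K$.

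\begin{lm}\label{lm:relay}
Let $N$ be as in Lemma {\rm\ref{lm:chan}}. In the stationary model $(K,\pm)$,
$$\pm\E\,\theta_k(0)\ge\frac k2\qquad(1\le k\le K).$$
\end{lm}

\begin{proof}
Consider $(K,+)$, and put $D_k=k/2-\theta_k$. Then $D_0=D_{K+1}=0$. For all real $y$ and $z$,
$$y+\chi(z-y)\ge\min\{y+1,z\}.$$
With $y=\theta_{k-1}$ and $z=\theta_{k+1}$, this gives
$$\frac k2-\big[\theta_{k-1}+\chi(\theta_{k+1}-\theta_{k-1})\big]\le\max\{D_{k-1},D_{k+1}\}-\frac12.$$
Average over $[t-2n_k,t-n_k)$ and use \eqref{eq:theta} and \eqref{eq:s}. We obtain
\begin{equation}\label{eq:key}
D_k(t)\le\big\langle\max\{D_{k-1},D_{k+1}\}\big\rangle_k(t-n_k)-\frac12+\av{s_k}_k(t)-O_k(t).
\end{equation}

Let $y_k=\E e^{5D_k(0)}$. These numbers are finite. For the chain, $\theta_k$ is bounded. For the diffusion, it is a bounded term plus finitely many averages of increments of $Y$, which is a Brownian motion with bounded drift.

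The first term on the right of \eqref{eq:key} is $\F_{t-n_k}$-measurable. Multiply by $5$, exponentiate, and apply \eqref{eq:chan}. Then use Jensen's inequality for the time average, the bound $e^{\max\{y,z\}}\le e^y+e^z$, and stationarity. This gives
$$y_k\le e^{-5/2+7/4}(y_{k-1}+y_{k+1})\quad(1\le k\le K),\qquad y_0=y_{K+1}=1.$$
Since $2e^{-3/4}<1$, the maximum of $y_0,\dots,y_{K+1}$ cannot be attained at an index in $\{1,\dots,K\}$. Hence $y_k\le1$, and Jensen's inequality gives $\E D_k(0)\le0$.

For $(K,-)$, apply the same argument to $-\theta_k$, $-s_k$ and $-O_k$. These satisfy \eqref{eq:theta} and \eqref{eq:s} because $\chi$ is odd.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:g}}]
Take $N$ so large that Lemma \ref{lm:chan} holds and $\frac32a_1\le\min\{\eps,\frac1{100}\}$. Then $g$ is strictly positive and $|g-\frac12|\le\eps$. By Lemma \ref{lm:mem},
$$v_n\le\frac{100}{99}\cdot\frac{21}2\sqrt{\frac{22}n}\le\frac{50}{\sqrt n}.$$

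Let $\mu^{K,\pm}$ be the stationary laws of the truncated chains. Since $\theta_1=\av x_1/a_1$, Lemma \ref{lm:relay} gives
$$\pm\int x_0\,d\mu^{K,\pm}\ge\frac{a_1}2.$$
Let $\mu^\pm$ be weak limit points as $K\to\infty$. They are stationary and satisfy the same inequalities. For every continuous function $f$ of the past,
$$\int\big(x_0-G^{K,\pm}(0)\big)f\,d\mu^{K,\pm}=0.$$
By \eqref{eq:unif} and the continuity of $G$, this passes to the limit. So $G(0)$ is the conditional mean of $x_0$ under $\mu^\pm$, which means that both are $g$-measures.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:ou}}]
Choose $N$ in the same way. Property (i) follows from Lemma \ref{lm:mem} and the uniform convergence of the series for $G$. Assumption \ref{asp} holds with $V=1+|x|^2$. Also $|q_{ij}-\frac14|\le\eps$ and
$$v(t)\le\frac{100}{99}\cdot30\sqrt{\frac{22}t}\le\frac{150}{\sqrt t}.$$
This proves (ii).

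We have $dY^1=\alpha^1dt+dW^1$ and $\theta_1(0)=(Y^1(0)-Y^1(-N))/(a_1N)$. Lemma \ref{lm:relay} therefore gives
\begin{equation}\label{eq:mean}
\pm\E\,\alpha^1(0)\ge\frac{a_1}2
\end{equation}
in the stationary model $(K,\pm)$.

By (i), the pair $(X_t,\alpha(t))$ is a Markov process on $C((-\infty,0];\R^2)\times S$. We give this space the locally uniform topology. Let $Q_t$ and $Q_t^{K,\pm}$ be the semigroups of this pair in the full and truncated models.

For a fixed regime path and a fixed Brownian path, the solution of \eqref{eq:ou} depends continuously on its initial history. The rates are continuous and bounded by $1$, and $\mathfrak m$ has finite mass because $S$ is finite. So \eqref{eq:dens} and dominated convergence show that $Q_t$ is Feller. By \eqref{eq:dens} and \eqref{eq:unif}, we also have $\sup|Q_t^{K,\pm}f-Q_tf|\to0$ for every bounded measurable $f$.

The stationary laws of the truncated models are tight. Indeed,
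$$X(t)=\int_{-\infty}^te^{u-t}\alpha(u)\,du+\int_{-\infty}^te^{u-t}\,dW(u).$$
The first term is bounded and Lipschitz uniformly in $K$, and the law of the second does not depend on $K$. Weak limit points are invariant for $Q_t$ by the preceding paragraph. They inherit \eqref{eq:mean}, which proves (iii).
\end{proof}

\begin{rmk}
The transition is visible in the finite-memory setting of \cite{NY18}. The diffusions $(K,+)$ and $(K,-)$ have memory at most $r=22n_K$, and each is ergodic. Their rates differ uniformly by $O(r^{-1/2})$. Yet their stationary means of $\alpha^1$ differ by at least $a_1$, however large $r$ is.
\end{rmk}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma {\rm\ref{lm:small}}]
By \eqref{eq:dens}, the law $\PP_\phi$ on $[0,2]$ dominates $e^{-2M}$ times the law of the process with constant rates $\underline q_{ij}$ started at $\phi(0)$. It suffices to treat the latter process, in which the regime is independent of $W$.

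The set $\{V\le4R_0\}$ involves finitely many regimes and a bounded set of positions. For each of these regimes, fix a route to $i^*$ as in Assumption \ref{asp}(iii). With probability bounded away from zero, the chain follows this route before time $1$ and then stays at $i^*$ until time $2$.

The inequality $\LL_iV\le MV+C_2$ shows that a diffusion in a fixed regime, started in a given ball, stays in a sufficiently large ball for unit time with probability at least $\frac12$. Apply this successively along the finitely many routes. Given any such regime path, $X(1)$ lies in a fixed closed ball $\mathbb B$ with probability bounded away from zero.

Finally, consider the diffusion in regime $i^*$, killed on leaving a larger ball. Its coefficients are Lipschitz and uniformly elliptic there. Its transition density at time $1$ is therefore bounded below on $\mathbb B\times\mathbb B$; compare the appendix of \cite{NY18}. The lemma follows, with $\nu_0$ the uniform law on $\mathbb B\times\{i^*\}$.
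\end{proof}

\begin{proof}[Proof of Lemma {\rm\ref{lm:over}}]
Along a common path on $[0,T]$, let $\lambda_j(t)$ and $\lambda'_j(t)$ be the rates of a jump to $j$ for the initial histories $\phi$ and $\psi$. Then
$$H(t):=\sum_j\Big(\sqrt{\lambda_j(t)}-\sqrt{\lambda'_j(t)}\Big)^2\le h(a+t).$$
The rates $\hat\lambda_j=\sqrt{\lambda_j\lambda_j'}$ have sum at most $M$. Let $\hat p$ be the corresponding probability density \eqref{eq:dens}, and let $\hat\E$ be its expectation. We have
\begin{equation}\label{eq:aff}
\sqrt{p_\phi p_\psi}=\hat p\,\exp\Big(-\frac12\int_0^TH\,dt\Big)\ge\hat p\,e^{-I/2}.
\end{equation}
By the Cauchy--Schwarz inequality,
$$e^{-I}\le\int\min\{p_\phi,p_\psi\}\,d\mathfrak m\int\max\{p_\phi,p_\psi\}\,d\mathfrak m=\omega(2-\omega).$$
Thus $\omega\ge e^{-I}/2$ and $(1-\omega)^2\le1-e^{-I}\le I$, which proves \eqref{eq:o1}.

Now let $v(a)\le1$. Then $\lambda_j$ and $\lambda'_j$ vanish together. Put $\ell_j=\log(\lambda_j/\lambda_j')$ and $L=\log(p_\phi/p_\psi)$. Note that
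$$\sum_j\hat\lambda_j\ell_j^2\le16\sum_j\hat\lambda_j\sinh^2(\ell_j/4)=4H.$$
Under $\hat p$, the variable $L$ is the sum of a compensated jump martingale, with second moment at most $4I$, and the term
$$\int_0^T\sum_j\hat\lambda_j\big(\ell_j-2\sinh(\ell_j/2)\big)\,dt.$$
For $|\ell|\le1$ we have $|\ell-2\sinh(\ell/2)|\le|\ell|^3/20$. Therefore
\begin{equation}\label{eq:L}
\hat\E|L|\le2\sqrt I+\tfrac15v(a)I.
\end{equation}
Since $\min\{p_\phi,p_\psi\}=\sqrt{p_\phi p_\psi}\,e^{-|L|/2}$, Jensen's inequality and \eqref{eq:aff} give
$$\omega\ge\exp\big(-\tfrac12I-\tfrac12\hat\E|L|\big).$$
Together with \eqref{eq:L}, this proves \eqref{eq:o2}.

In discrete time, $I=\frac14\sum_{n=a}^{a+T-1}v_n^2$. Consider a step at which the pasts agree in their last $n$ symbols. Let $g$ and $g'$ be the two laws of the next letter, and put
$$\ell=\log(g/g'),\qquad\gamma=\sum\sqrt{gg'},\qquad\hat g=\sqrt{gg'}/\gamma,$$
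with sums taken over the alphabet. Since $g$ and $g'$ both sum to one,
$$\gamma\sum\hat g\cosh(\ell/2)=1,\qquad\sum\hat g\sinh(\ell/2)=0.$$
As $|\ell|\le v_n$, the first identity gives $\gamma\ge e^{-v_n^2/8}$. If $\hat p$ is the path law generated by the kernels $\hat g$, it follows that $\sqrt{p_\phi p_\psi}\ge\hat p\,e^{-I/2}$.

When $v_n\le1$, the second identity gives $|\sum\hat g\ell|\le v_n^3/20$. The variance of $\ell$ under $\hat g$ is at most $v_n^2$. The martingale decomposition of $L$ now gives \eqref{eq:L}. Both bounds follow as before.
\end{proof}

\end{document}
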